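\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bA}{\mathbf A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\tH}{\widetilde H}
\newcommand{\sE}{\mathsf E}
\newcommand{\sU}{\mathsf U}
\newcommand{\sV}{\mathsf V}
\newcommand{\sW}{\mathsf W}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\title[A transition in the local eigenvalue statistics]{From Gaussian analytic functions to Ginibre statistics for one dimensional random nonselfadjoint pseudodifferential operators}
\author{Claude}
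\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study confining one-dimensional nonselfadjoint $h$-pseudodifferential operators perturbed by a random matrix with independent entries of size $\delta$. For $\delta$ below a high power of $h$, Nonnenmacher and Vogel proved that the local eigenvalue statistics are those of the zeros of a determinant of Gaussian analytic functions. We determine these statistics in the whole range $h^M\le\delta\ll h^{1/2}$, assuming three moments. A sharp transition occurs at $h/\delta^2=\sigma\log(1/h)+O(1)$, where $\sigma/\pi$ is the Weyl density. The Gaussian analytic statistics persist up to this window, Ginibre statistics hold beyond it, and a universal one-parameter family of point processes joins the two inside it. We also prove the quadratic repulsion conjectured by Nonnenmacher and Vogel.
\end{abstract}
\maketitle
\tableofcontents

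\section{Introduction}
The resolvent of a nonselfadjoint operator can be large far from its spectrum, and a tiny perturbation may then move the eigenvalues by a macroscopic amount. Such perturbations are rarely under control, so it is natural to take them at random. For semiclassical pseudodifferential operators, Hager \cite{Ha} and Hager--Sj\"ostrand \cite{HS} showed that the perturbed eigenvalues obey a Weyl law. In dimension one their spacing is then of order $h^{1/2}$.

Vogel \cite{Vo} computed the two-point function at this scale for a model operator. Nonnenmacher and Vogel \cite{NV} then found the full limiting process for a large class of operators. For a random matrix perturbation it is the zero set of a determinant of Gaussian analytic functions (GAFs). Their proof uses first order perturbation theory for a Grushin problem. In the normalization below, it requires $\delta\le h^\kappa$ with $\kappa>5$, and entries with more than four moments.

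Random matrix theory suggests a different limit, the Ginibre process \cite{Gi}. It is known to describe the bulk of many deformed Ginibre matrices \cite{ASS,MO,Os,Zh}. The results closest to ours, due to Maltsev--Osman \cite{MO} and Osman \cite{Os}, allow small noise. They assume that the singular values of the deterministic part have a positive density at $0$, whereas for our operators this density vanishes linearly. A logarithmic coupling scale also appears for the eigenvectors of the non-Hermitian Rosenzweig--Porter model \cite{Fy}; see \cite{CEH} for related work.

We show that both kinds of statistics occur for the same operator, and we describe the passage from one to the other.

\subsection{Presentation of the results for a model case}
Let $(e_k)_{k\ge0}$ be the orthonormal eigenbasis of $-\partial_x^2+x^2$, and let $N=\lceil C_1/h^2\rceil$ with $C_1$ large. For an operator $P_h$ on $L^2(\R)$ and a point $z_0\in\C$, set
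\begin{equation}\label{model}
P^\delta=P_h+\delta\sum_{0\le j,k<N}q_{jk}\,e_j\otimes e_k^*,\qquad
\cZ_h=\sum_{z\in\operatorname{Spec}P^\delta}\delta_{(z-z_0)h^{-1/2}}.
\end{equation}
Eigenvalues are counted with algebraic multiplicity. The $q_{jk}$ are independent copies of a random variable $\alpha$ with
\begin{equation}\label{moments}
\E\alpha=\E\alpha^2=0,\qquad \E|\alpha|^2=1,\qquad \E|\alpha|^3<\infty .
\end{equation}
This is the matrix perturbation of \cite{NV}, with their prefactor $1/N$ absorbed in $\delta$.

\subsection{The two extreme point processes}
The GAF $g_s(w)=\sum_n\xi_n(\sqrt s\,w)^n/\sqrt{n!}$ has independent standard complex Gaussian coefficients $\xi_n$, and covariance $e^{sw\bar w'}$. The Ginibre process of intensity $\sigma/\pi$ is the determinantal process with kernel
\[
K_\sigma(w,w')=\frac\sigma\pi\,e^{\sigma(w\bar w'-|w|^2/2-|w'|^2/2)} .
\]

\begin{thm}[Complex harmonic oscillator]\label{t1}
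Let $P_h=-h^2\partial_x^2+ix^2$, let $z_0=X_0+iY_0$ with $X_0,Y_0>0$, and put $\sigma=(2\sqrt{X_0Y_0})^{-1}$. Suppose $h^M\le\delta=o(h^{1/2})$ for some fixed $M$.
\begin{enumerate}
\item If $h/\delta^2-\sigma\log(1/h)\to+\infty$, then $\cZ_h$ converges in distribution to the zeros of a $2\times2$ determinant of independent copies of $g_{\sigma/2}$.
\item If $h/\delta^2-\sigma\log(1/h)\to-\infty$, then $\cZ_h$ converges in distribution to the Ginibre process of intensity $\sigma/\pi$.
\end{enumerate}
\end{thm}

\section{Main results -- general framework}
\subsection{Semiclassical framework}
Let $m$ be an order function on $\R^2$ with
\begin{equation}\label{conf}
m(\rho)\ge c\langle\rho\rangle^{\kappa}\quad\text{for some }\kappa>1 .
\end{equation}
Let $P_h$ be the Weyl quantization of $p\sim p_0+hp_1+\cdots\in S(m)$. We assume that $|p_0-z_{\rm out}|\ge m/C$ for some $z_{\rm out}\in\C$. We fix $z_0\in p_0(\R^2)$ such that $\{\Re p_0,\Im p_0\}\ne0$ on $p_0^{-1}(z_0)$. Apart from \eqref{conf}, these are the hypotheses of \cite{NV}.

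The energy shell $p_0^{-1}(z_0)$ consists of $2J$ points $\rho_\pm^j=(x^j_\pm,\xi^j_\pm)$, $1\le j\le J$, labelled so that
\[
\sigma_\pm^j=\frac{\mp1}{\{\Re p_0,\Im p_0\}(\rho^j_\pm)}>0 .
\qquad\text{We set}\quad \sigma=\frac12\sum_{j=1}^J(\sigma_+^j+\sigma_-^j).
\]

\subsection{Adding a random perturbation}
We keep \eqref{model} and \eqref{moments}. Let $\Pi$ be the orthogonal projector onto the span of $e_0,\dots,e_{N-1}$, and let $\Pi^\perp=1-\Pi$. Fix a real $\psi\in C_c^\infty(\R^2)$ equal to $1$ near the energy shell. For $C_1$ large, it is proved in \cite[Section 4.3]{NV} that
\begin{equation}\label{micro}
\|\Pi^\perp\psi^w\|=O(h^\infty).
\end{equation}
The spectrum of $P^\delta$ is discrete or equal to $\C$. We will see that the probability of the second case tends to $0$; in that case we put $\cZ_h=0$.

\subsection{Universal limiting point processes}
\begin{thm}\label{main}
There are numbers $T_h=\sigma\log(1/h)+O(1)$, depending only on $P_h,z_0,C_1$, and point processes $\cZ^\theta$, $\theta\in[-\infty,+\infty]$, with the following property. If $h\to0$ along any sequence for which
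\[
h^M\le\delta=o(h^{1/2}),\qquad h/\delta^2-T_h\longrightarrow\theta,
\]
then $\cZ_h\to\cZ^\theta$ in distribution, for the vague topology on $\C$. Moreover:
\begin{enumerate}
\item $\cZ^{+\infty}$ is the zero process of $\det(g^{ij})_{i,j\le J}$, where the $g^{ij}$ are independent GAFs with parameters $(\sigma_-^i+\sigma_+^j)/2$.
\item $\cZ^{-\infty}$ is the Ginibre process of intensity $\sigma/\pi$.
\item The law of $\cZ^\theta$ depends only on $\theta$ and the $\sigma_\pm^j$, and is continuous in $\theta\in[-\infty,+\infty]$.
\end{enumerate}
\end{thm}

Every sequence has a subsequence along which $h/\delta^2-T_h$ converges in $[-\infty,+\infty]$. The theorem therefore lists all possible limits in this range of $\delta$. It contains Theorem \ref{t1}.

\begin{rem}
The Hermite functions spread over $|x|\lesssim1/h$, so the perturbation in \eqref{model} is not small in norm near the threshold. For Gaussian entries, the proof applies to any finite rank orthogonal projector $\Pi$ with Schwartz range that satisfies \eqref{micro}. With the first $C/h$ eigenfunctions of the semiclassical oscillator, the perturbation has norm $O(\delta h^{-1/2})=o(1)$.
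\end{rem}

\subsection{Correlations of the subcritical process}
The next result shows that the transition is a genuine one. Its first part is the repulsion conjecture of \cite[Section 2]{NV}, and its second part confirms a prediction made there. We write $\Delta(w)=\prod_{i<j}(w_i-w_j)$.

\begin{thm}\label{rep}
The $k$-point function of $\cZ^{+\infty}$ equals $|\Delta(w)|^2$ times a continuous, strictly positive function on $\C^k$. For every $J$, its two-point function differs from that of $\cZ^{-\infty}$.
\end{thm}

We do not treat random potentials or couplings $\delta\gtrsim h^{1/2}$, and we do not prove that $\theta\mapsto\cZ^\theta$ is injective. Hypothesis \eqref{conf} ensures that the part of phase space far from the energy shell contributes only $O(1)$ to $T_h$.

\subsection{Outline of the proofs}
Section \ref{s3} contains the semiclassical estimates. In Sections \ref{s4} and \ref{s5} the entries are Gaussian. Section \ref{s4} treats $\theta=+\infty$ by running the noise as a Brownian motion in a Grushin problem. The threshold is the blow-up time of a Riccati equation. Section \ref{s5} treats $\theta<+\infty$. It starts from the exact formula for correlation functions used in \cite{MO}, and its Ginibre asymptotics follow the scheme of that paper. Section \ref{s6} removes the Gaussian assumption. There we compare log-determinants as in \cite{TV}, with a bootstrap in the spirit of \cite{KY}. Section \ref{s7} proves Theorem \ref{rep}, using divided differences as \cite{NS} does for a scalar GAF.

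Throughout, $\|\cdot\|_q$ is a Schatten norm and $G$ is a matrix with independent standard complex Gaussian entries. We put
\[
\bA=h^{-1/2}(P_h-z_0),\qquad t=\delta^2/h\to0,\qquad Q=\sqrt t\sum q_{jk}\,e_j\otimes e_k^* .
\]
Thus $\cZ_h$ is the spectrum of $\bA+Q$. The variables $w,w',z$ range over arbitrary fixed discs.

\section{Resolvent estimates}\label{s3}
For an operator $A$ and $\eta>0$, set $H=H_A(\eta)=(A^*A+\eta^2)^{-1}$, $\tH=(AA^*+\eta^2)^{-1}$, and
\[
\cG=\cG_A(\eta)=\begin{pmatrix}\eta&A\\-A^*&\eta\end{pmatrix}^{-1}
=\begin{pmatrix}\eta\tH&-AH\\HA^*&\eta H\end{pmatrix}.
\]
Then $\|\cG\|\le1/\eta$ and $\cG^*\cG=\cG\cG^*=\diag(\tH,H)$.

\subsection{The unperturbed operator}
Let $a=(x+\partial_x)/\sqrt2$, and define the model operator
\[
\bA_\infty=\bigoplus_j\Big((2/\sigma_+^j)^{1/2}a\oplus(2/\sigma^j_-)^{1/2}a^*\Big).
\]
Fix a smooth real function $d(x)$ with $|d(x)|\asymp\dist(x,\{x_\pm^j\})$, whose derivatives of positive order are bounded.

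\begin{lem}\label{res}
Take $A=\bA$. Uniformly for $1\le\eta\le h^{-1/2}$,
\begin{gather}
\tr H=\sigma\log\frac1{h\eta^2}+O(1),\qquad\|\cG\|_q=O(\eta^{2/q-1})\quad(q>2),\label{r1}\\
\|\Pi^\perp\cG\|_q+\|\cG\Pi^\perp\|_q=O(h^{1/2-1/q})\quad(2\le q\le\infty),\qquad\|d\,\cG\|=O(h^{1/2}).\label{r2}
\end{gather}
If $\eta\to\infty$ and $h\eta^2\to0$, then
\begin{equation}\label{r3}
\eta^2\tr H^2\to\sigma,\qquad\eta^2\tr H\tH\to\sigma,\qquad\eta\tr H^2A^*\to0 .
\end{equation}
If $\eta=1$, there are unitary maps $U_h$ such that
\begin{equation}\label{r4}
\|U_h^*\cG U_h-\cG_{\bA_\infty}\|_3\to0 .
\end{equation}
\end{lem}

\begin{proof}
The resolvent identity reduces the bounds to the case $\eta\ge C_0$, with $C_0$ large. Put
\[
\lambda=\min\big(1,(\dist(\rho,p_0^{-1}(z_0))^2+h\eta^2)^{1/2}\big).
\]
As in \cite{HS}, we use the Weyl calculus \cite[Chapter 18]{Ho} for the metric $d\rho^2/\lambda^2$. Its Planck function $h/\lambda^2$ is at most $\eta^{-2}$. With $\zeta=h^{-1/2}(p_0-z_0)$, we have $(|\zeta|^2+\eta^2)^{1/2}\asymp h^{-1/2}m\lambda$. Hence
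\[
s=\frac1{|\zeta|^2+\eta^2}\begin{pmatrix}\eta&-\zeta\\\bar\zeta&\eta\end{pmatrix}\in S\Big(\frac{h^{1/2}}{m\lambda}\Big),\qquad
\cG=s^w(1-r^w)^{-1},\quad r\in S(h/\lambda^2).
\]
Decompose $s$ dyadically in $\lambda$. The piece $\lambda\asymp2^n\eta h^{1/2}$ has norm $O(2^{-n}/\eta)$ and Hilbert--Schmidt norm $O(1)$; for the last piece we use $m^{-1}\in L^2$. Interpolation gives the bound on $\|\cG\|_q$.

By the trace class criterion of \cite{Ho2}, $\|(s^w)^*s^wr^w\|_1\le Ch\int m^{-2}\lambda^{-4}=O(\eta^{-2})$. Therefore
\[
\tr H=\tfrac12\|\cG\|_2^2=\frac1{2\pi h}\int\frac{d\rho}{|\zeta|^2+\eta^2}+O(1).
\]
The push-forward of $d\rho$ by $p_0$ has a smooth density near $z_0$, equal to $2\sigma$ at $z_0$. This gives \eqref{r1}.

The traces in \eqref{r3} are traces of products of three or four blocks of $\cG$ and $\cG^*$. Replacing such a trace by $(2\pi h)^{-1}$ times the integral of the product of the symbols changes \eqref{r3} by $O(\eta^{-2})$. The resulting integrals tend to $\frac\sigma\pi\int_\C(1+|\zeta|^2)^{-2}=\sigma$ in the first two cases, and to $\frac\sigma\pi\int_\C\bar\zeta(1+|\zeta|^2)^{-2}=0$ in the third.

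Since $1-\psi\in S(\lambda)$ and $d\in S(m\lambda)$, we have $(1-\psi)\#s\in S(h^{1/2}/m)$ and $d\#s\in S(h^{1/2})$. With \eqref{micro}, interpolation and the same argument for the adjoint, this gives \eqref{r2}.

Finally, a linear symplectic map takes $dp_0(\rho_\pm^j)$ to the symbol of the corresponding summand of $\bA_\infty$. Quantize this map, the dilation by $h^{1/2}$ and the translation to $\rho^j_\pm$, and sum over the $2J$ points. We get uniformly bounded maps $W_h:L^2(\R)^{2J}\to L^2(\R)$, which are asymptotically isometric on each fixed vector. By Taylor's formula, $\bA W_h-W_h\bA_\infty\to0$ on Schwartz functions, and likewise for the adjoints. Thus $\cG W_h-W_h\cG_{\bA_\infty}\to0$ strongly.

Let $\pi_n$ project onto the first $n$ Hermite functions in each summand. For $\eta=C_0$, each fixed dyadic piece of $s$ is bounded in $C_c^\infty$ in the rescaled coordinates, and the norms of the pieces are summable. Hence
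\[
\lim_{n\to\infty}\limsup_{h\to0}\|\cG(1-W_h\pi_nW_h^*)\|=0 .
\]
Let $n=n(h)\to\infty$ slowly, and choose $U_h$ close to $W_h$ on the range of $\pi_n$. This gives \eqref{r4} in operator norm. The bound on $\|\cG\|_{5/2}$ upgrades it to $\|\cdot\|_3$.
\end{proof}

Applying \eqref{r2} to $(0,u)=\cG(1)(\bA u,u)$, we obtain
\begin{equation}\label{ell}
\|d\,u\|+\|\Pi^\perp u\|\le Ch^{1/2}\big(\|(\bA-w)u\|+\|\Pi u\|\big),
\end{equation}
and the same estimate for $\bA^*$.

\subsection{Reduction to a finite matrix}\label{s32}
The operator $\mathbf D=\Pi^\perp\bA\Pi^\perp$ on the range of $\Pi^\perp$ is Fredholm of index $0$. We assume that it is invertible. This can be arranged by adding to $\bA$ an arbitrarily small finite rank operator. The addition affects none of our estimates, and we remove it at the end of Section \ref{s6}. Then $\mathbf D^{-1}$ is Hilbert--Schmidt. Outside a discrete set of $w'$, define the $N\times N$ matrix
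\[
A(w')=\Pi\bA\Pi-\Pi\bA\Pi^\perp(\mathbf D-w')^{-1}\Pi^\perp\bA\Pi,
\]
and put
\begin{equation}\label{F}
F(w,w')=f(w')\det(A(w')-w+Q),\qquad f(w')={\det}_2(1-w'\mathbf D^{-1}).
\end{equation}
By Schur's formula, $F$ is a regularized determinant of $\bA-w\Pi-w'\Pi^\perp+Q$, up to a nonvanishing entire factor. So $F$ is entire, and $\cZ_h$ is the zero process of $F(w,w)$. We define $T_h=\tr H_{A(0)}(1)$.

\begin{lem}\label{fin}
The statements \eqref{r1}, \eqref{r3} and \eqref{r4} hold for $A=A(w')$, with $\cG$ extended by zero. Moreover, if $1\le\eta\le ch^{-1/2}$ and $q\ge1$, then
\begin{equation}\label{der}
\|\tH^{1/2}A'(w')H^{1/2}\|_q=O(h^{1-1/q}).
\end{equation}
\end{lem}

\begin{proof}
By Schur's formula, $\cG_{A(w')}=\Pi\widehat\cG\Pi$, where
\[
\widehat\cG=(\cG_\bA^{-1}-V)^{-1},\qquad V=\Pi^\perp\begin{pmatrix}\eta&w'\\-\bar w'&\eta\end{pmatrix}.
\]
For $\eta\le ch^{-1/2}$, \eqref{r2} and a Neumann series give $\widehat\cG=\cG_\bA+\cG_\bA\Pi^\perp O(\eta)\Pi^\perp\cG_\bA$. Hence $\widehat\cG$ satisfies the first bound in \eqref{r2}, and $\|\widehat\cG-\cG_\bA\|_1=O(\eta)$. It follows that
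\[
\|\cG_{A(w')}\|_2^2=\|\cG_\bA\|_2^2+O(1),\qquad
\|\cG_{A(w')}-\cG_\bA\|_q=O\big(\eta^{2/q-1}(h\eta^2)^{1/2-1/q}\big).
\]
This proves the first assertion; for larger $\eta$, \eqref{r1} follows by monotonicity. The left side of \eqref{der} equals $\|\partial_{w'}\cG_{A(w')}\|_q$, which is at most $\|\widehat\cG\Pi^\perp\|_{2q}\|\Pi^\perp\widehat\cG\|_{2q}$.
\end{proof}

\section{Grushin problem and the subcritical regime}\label{s4}
\begin{prop}\label{sub}
If $\alpha$ is Gaussian, $\delta\ge h^M$ and $1/t-T_h\to+\infty$, then $\cZ_h\to\cZ^{+\infty}$.
\end{prop}

\subsection{The unperturbed problem}
We use the following facts from \cite[Sections 3, 4 and 5.1]{NV}; the last one goes back to \cite{Ha}. There are unit vectors $e_\pm^j(w)$, microlocalized at $\rho_\pm^j$, with
\[
(\bA-w)e_+^j(w)=O(h^\infty),\qquad(\bA-w)^*e_-^j(w)=O(h^\infty).
\]
Their overlaps for different $j$ are $O(h^\infty)$, and $|(e^j_\pm(w)|e^j_\pm(0))|$ is bounded below. The rescaled vectors $u^j_\pm(w)=e^j_\pm(w)/(e^j_\pm(w)|e^j_\pm(0))$ satisfy
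\begin{equation}\label{ov}
(u_+^j(w)|u_+^j(w'))\to e^{\sigma_+^jw\bar w'/2},\qquad(u_-^j(w')|u_-^j(w))\to e^{\sigma_-^jw\bar w'/2}.
\end{equation}
Finally, for every $u$ in the domain,
\begin{equation}\label{apri}
\Big\|u-\sum_j(u|e_+^j(w))e_+^j(w)\Big\|\le C\|(\bA-w)u\|+O(h^\infty)\|u\| .
\end{equation}

Let $R_+u=((u|e_+^j(0)))_j$ and $R_-v=\sum_jv_je_-^j(0)$. Suppose that $(\bA-w)u+R_-v=y$ and $R_+u=y_+$. Pairing the first equation with the $e_-^j(w)$ bounds $v$ by $C\|y\|+O(h^\infty)\|u\|$. Then \eqref{apri} and the second equation bound $u$. Since the index is zero,
\[
\begin{pmatrix}E&E_+\\E_-&E_{-+}\end{pmatrix}(w)=\begin{pmatrix}\bA-w&R_-\\R_+&0\end{pmatrix}^{-1}
\]
exists, is holomorphic and is $O(1)$. Up to $O(h^\infty)$, the block $E_{-+}$ vanishes, and the columns of $E_+$ and $E_-^*$ are the $u_+^j$ and the $u_-^j$.

With $H=H_\bA(1)$ we have $E(0)=H\bA^*(1-R_-E_-(0))+HE(0)$. So $\|E(0)-H\bA^*\|_{3/2}=O(1)$. Lemma \ref{res} now gives
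\begin{equation}\label{init}
\|E(0)\|_3=O(1),\qquad T:=\|\Pi E(0)\Pi\|_2^2=T_h+O(1).
\end{equation}
We also have $E(w)-E(0)=wE(w)E(0)$.

\subsection{The perturbed problem}
\begin{proof}[Proof of Proposition \ref{sub}]
Let $Q_s$, $0\le s\le t$, be a matrix of independent complex Brownian motions, with $Q_t=Q$. Replace $\bA$ by $\bA+Q_s$ in the Grushin problem, and write
\[
\sE=\Pi E\Pi,\qquad\sU=\Pi E_+,\qquad\sV=E_-\Pi,\qquad\sW=E_{-+} .
\]
These blocks are holomorphic in $Q_s$. As long as the problem is invertible, It\^o's formula gives
\[
d\sE=-\sE\,dQ\,\sE,\quad d\sU=-\sE\,dQ\,\sU,\quad d\sV=-\sV\,dQ\,\sE,\quad d\sW=-\sV\,dQ\,\sU .
\]
Invertibility can be lost only if $\sE$ blows up, since $(1+Q_s\sE_0)^{-1}=1-Q_s\sE_s$. Put
\[
\Lambda=\frac1{1-sT},\qquad\tau=\int_0^t\Lambda^2\,ds=\frac1{1/t-T}\longrightarrow0 .
\]

Fix $R$. For $u=\sum u_nw^n$ with scalar or matrix coefficients, let $|u|_R^2=\sum(1+n)^2R^{2n}\|u_n\|_2^2$. This norm controls the supremum on $|w|\le R$. Up to a constant, it is submultiplicative for products and tensor products. Write $\sE(w)=e+\mathsf D(w)$ with $e=\sE(0)$, and set $b=\|e\|_2^2$ and $c(w)=\tr\mathsf D(w)e^*$. Consider the Hilbert space valued process
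\[
x=(x_1,x_2,x_3,x_4)=\big(\Lambda^{-2}(b-T\Lambda),\ \Lambda^{-4}\|e\|_4^4,\ \Lambda^{-2}c,\ \Lambda^{-2}|\mathsf D|_R^2\big).
\]
By \eqref{init}, $\|x(0)\|=O(1)$. Stop the process when $\|x\|$ reaches $\|x(0)\|+1$. Before that time, $\|e\|_4+|\mathsf D|_R=O(\Lambda)$, so the problem stays invertible for $|w|\le R$.

We compute drifts with the rule $dQ^*B\,dQ=(\tr B)\,ds$. The drifts of $b$, $\|e\|_4^4$ and $c$ are $b^2$, $4b\|e\|_4^4$ and $2bc+c^2$. The drift of $|\mathsf D|_R^2$ is
\[
|e\otimes\mathsf D+\mathsf D\otimes e+\mathsf D\otimes\mathsf D|_R^2=2b|\mathsf D|_R^2+O\big(|c|_R^2+|\mathsf D|_R^4\big).
\]
Since $\Lambda'=T\Lambda^2$, the terms containing $T$ cancel, and the drift of $x$ is
\[
\Lambda^2\big(x_1^2,\ 4x_1x_2,\ 2x_1x_3+x_3^2,\ 2x_1x_4+O(1)\big).
\]
The martingale parts of $b$, $c$ and $|\mathsf D|^2_R$ are sums of terms $\tr(B\,dQ)$ and their conjugates. Here $B$ is a product of three factors taken from $e$, $\mathsf D$ and their adjoints, so that $\|B\|_2=O(\Lambda^3)$. For $\|e\|_4^4$ there are five factors. Thus the quadratic variation of $x$ also grows at rate $O(\Lambda^2)$. By Doob's inequality, the process is stopped before time $t$ with probability $O(\tau)$.

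Before stopping we have $\|\sE(w)\|=O(\Lambda)$ and $\tr\sE(w')^*\sE(w)=T\Lambda+O(\Lambda^2)$. Hence
\[
\Gamma(w,w')=\Lambda^{-1}\sU(w')^*\sU(w)
\]
has drift $O(\Lambda^2)\Gamma(w,w')$. Its quadratic variation has rate $O(\Lambda^2)\|\Gamma(w,w)\|\|\Gamma(w',w')\|$. Gronwall's lemma gives $\E\sup_s\|\Gamma_s-\Gamma_0\|^2=O(\tau)$ for the stopped process. The same holds for $\Lambda^{-1}\sV(w)\sV(w')^*$. By \eqref{ov}, the stopped conformal martingales $\sW_{ij}$ therefore satisfy, in $L^1$,
\begin{align*}
\tau^{-1}\big\langle\sW_{ij}(w),\overline{\sW_{kl}(w')}\big\rangle_t
&=\tau^{-1}\int(\sV(w)\sV(w')^*)_{ik}\,(\sU(w')^*\sU(w))_{lj}\,ds\\
&\longrightarrow\delta_{ik}\delta_{jl}\,e^{(\sigma_-^i+\sigma_+^j)w\bar w'/2}.
\end{align*}
Also $\tau^{-1/2}\sW_0=O(h^\infty)$, because $\tau\ge t\ge h^{2M}$. The martingale central limit theorem gives the convergence of the finite dimensional distributions of $\tau^{-1/2}\sW_t$ to those of $(g^{ij})$. The uniform second moment bound gives tightness among holomorphic functions on $|w|<R$. The eigenvalues are the zeros of $\det\sW_t$, so Hurwitz's theorem concludes the proof.
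\end{proof}

\section{Local statistics in the critical and supercritical regimes}\label{s5}
\begin{prop}\label{sup}
If $\alpha$ is Gaussian, $t\to0$ and $1/t-T_h\to\theta<+\infty$, then $\cZ_h$ converges in distribution. The limit depends only on $\theta$ and the $\sigma^j_\pm$. For $\theta=-\infty$ it is the Ginibre process of intensity $\sigma/\pi$.
\end{prop}

We first prove this for the zeros of $F(\cdot,0)$, which are the eigenvalues of $A(0)+\sqrt t\,G$.

\subsection{An exact formula}
Let $X(w)$ be a holomorphic Gaussian $n\times n$ matrix function. Assume that $X(w)v$ has a density $p_{w,v}$ for every unit vector $v$. The Kac--Rice formula \cite[Chapter 6]{AW} on $\C\times\mathbb{CP}^{n-1}$ (compare \cite{Fy}) states that, for $\Psi\ge0$,
\begin{equation}\label{KR}
\E\sum_{\det X(w)=0}\Psi(w,X)=\frac{\pi^{n-1}}{(n-1)!}\iint p_{w,v}(0)\,\E\big[|\partial_w\det X|^2\,\Psi\ \big|\ X(w)v=0\big]\,dv\,L(dw).
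\end{equation}
Here $dv$ is the uniform probability on the unit sphere, and $L$ is Lebesgue measure.

Fix $\eta>0$ and put $D_A=\det(A^*A+\eta^2)$. Let $\varphi=H^{1/2}g$, with $g$ a standard complex Gaussian vector. Let $\nu_A$ be the law of $\varphi$ conditioned on $\|\varphi\|^2=1/t$, multiplied by the density of $\|\varphi\|^2$ at $1/t$. In polar coordinates,
\begin{equation}\label{bos}
\frac1{\pi t^n(n-1)!}\int e^{-\|Av\|^2/t}\,u(v)\,dv=\frac{e^{\eta^2/t}}{\pi tD_A}\int u(\sqrt t\,\varphi)\,\nu_A(d\varphi).
\end{equation}
Let $A_\varphi$ be the compression of $A$ to $\varphi^\perp$, and let $\Phi=\varphi\oplus\varphi$, a $2n\times2$ matrix. For $\|\varphi\|^2=1/t$, Schur's formula gives
\begin{equation}\label{comp}
\begin{gathered}
\cG_{A_\varphi}=\cG-\cG\Phi(\Phi^*\cG\Phi)^{-1}\Phi^*\cG,\qquad D_{A_\varphi}=t^2r_A(\varphi)D_A,\\
r_A(\varphi)=\det\Phi^*\cG\Phi=\eta^2(H\varphi|\varphi)(\tH\varphi|\varphi)+|(HA^*\varphi|\varphi)|^2 .
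\end{gathered}
\end{equation}
For $Z=\diag(z_1,\dots,z_k)$ we use the known duality formula (see \cite{Gr,MO})
\[
\E\prod_{j=1}^k|\det(A+\sqrt t\,G-z_j)|^2=(\pi t)^{-k^2}e^{-k\eta^2/t}\,I(A)\prod_jD_{A-z_j},
\]
\begin{equation}\label{I}
I(A)=\int_{\C^{k\times k}}\frac{e^{-(\|S\|_2^2-k\eta^2)/t}}{\prod_jD_{A-z_j}}\det\begin{pmatrix}S&A-Z\\-(A-Z)^*&S^*\end{pmatrix}L(dS).
\end{equation}
In \eqref{I}, $S$ and $Z$ act on the first factor of $\C^k\otimes\C^n$, and $A$ acts on the second.

Condition on $(A+\sqrt t\,G-z)v=0$. The other eigenvalues are then those of $A_v+\sqrt t\,G$, in dimension $n-1$. Apply \eqref{KR} $k$ times and insert the formulas above. All powers of $t$ cancel, and the $k$-point function of $A+\sqrt t\,G$ is
\begin{equation}\label{rho}
\begin{gathered}
\varrho_k(z)=\pi^{-k-k^2}|\Delta(z)|^2I_0(A),\qquad I_k=I,\\
I_{j-1}(A)=\int I_j(A_\varphi)\prod_{i\le j}r_{A-z_i}(\varphi)\,\nu_{A-z_j}(d\varphi).
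\end{gathered}
\end{equation}

\subsection{Estimates for the two integrals}
We distinguish two cases.
\begin{itemize}
\item[(S)] If $\theta=-\infty$, choose $\eta$ so that $\tr H_{A(w')}(\eta)=1/t$. By \eqref{r1}, $\eta\to\infty$ and $h\eta^2\to0$.
\item[(C)] If $\theta\in\R$, take $\eta=1$.
\end{itemize}
Call a matrix \emph{admissible} if it is obtained from $A(w')-z$ by a bounded number of compressions to hyperplanes. A compression changes $\cG$ by an operator of rank at most $2$ and norm at most $2/\eta$. A translation acts by
\begin{equation}\label{trans}
\cG_{A-z}=\cG_A+\cG_{A-z}\begin{pmatrix}0&z\\-\bar z&0\end{pmatrix}\cG_A .
\end{equation}
It changes $\tr H$ by $2\Re(z\tr H^2A^*)+O(\|\cG\|_4^4)$. So all admissible matrices satisfy $\|\cG\|_q=O(\eta^{2/q-1})$ for $q>2$, and also the following, uniformly.

In case (S), \eqref{r3} holds and $\eta(\tr H-1/t)\to0$.

In case (C), $\vartheta=1/t-\tr H$ is bounded. Moreover, the eigenvalues $\mu_1\ge\mu_2\ge\cdots$ of $H$ satisfy $\liminf_h\mu_i\ge c/i$ for each $i$, by \eqref{r4} and interlacing.

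\begin{lem}\label{nu}
For admissible $A$, any matrix $B$ and any fixed $q\ge0$,
\[
\int|(Bg|g)-\tr B|^q\,d\nu_A\le C_q\,\eta\|B\|_2^q .
\]
In case (S), the mass of $\nu_A$ is $(1+o(1))\eta/\sqrt{2\pi\sigma}$.
\end{lem}

\begin{proof}
We may take $B$ Hermitian and $q$ even. By Fourier inversion,
\begin{equation}\label{four}
\int u\,d\nu_A=\frac1{2\pi}\int_\R e^{-iy/t}\,\E\big[u\,e^{iy\|\varphi\|^2}\big]\,dy .
\end{equation}
For a polynomial $u$, the expectation is $\det(1-iyH)^{-1}$ times the Wick expansion of $u$ with covariance $(1-iyH)^{-1}$. For our $u$, this expansion is $O(\|B\|_2^q(1+|y|/\eta)^q)$, because $\|H\|_2=O(1/\eta)$.

Next, $|\det(1-iyH)|^{-1}\le C_l(1+|y|/\eta)^{-l}$ for every $l$. In case (C) this follows from the lower bounds on the $\mu_i$. In case (S) we have $\mu_i\le\eta^{-2}$, so concavity bounds the left side by $(1+y^2/\eta^4)^{-\eta^4\tr H^2/2}$. This proves the inequality.

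In case (S), $e^{-iy\eta/t}\det(1-iy\eta H)^{-1}\to e^{-\sigma y^2/2}$. Dominated convergence gives the mass.
\end{proof}

\begin{lem}\label{fer}
For admissible $A$ we have $I(A)=O(\eta^{k^2})$. In case (S),
\[
\eta^{-k^2}I(A)\longrightarrow\pi^{k^2}\Big(\frac{2\pi}\sigma\Big)^{k/2}\sigma^{-k(k-1)}\,\frac{\det\big(\frac\pi\sigma K_\sigma(z_i,z_j)\big)}{|\Delta(z)|^2}.
\]
In case (C), suppose that $\vartheta$ converges, and that $\cG_A$ converges in $\|\cdot\|_3$ after an isometric embedding into a fixed space. Then $I(A)$ converges, and its limit depends only on these two limits.
\end{lem}

\begin{proof}
\emph{Domination.} By Fischer's inequality, the modulus of the determinant in \eqref{I} is at most
\[
\det\big(S^*S+(A-Z)^*(A-Z)\big)^{1/2}\det\big(SS^*+(A-Z)(A-Z)^*\big)^{1/2}.
\]
The two factors are treated alike. Write $S^*S=\eta^2+\eta Y$, $H_Z=\bigoplus_j H_{A-z_j}$ and $K=\eta H_Z^{1/2}YH_Z^{1/2}$. We must bound $e^{-\eta\tr Y/t}\det(1+K)$.

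In case (S), we have $\tr K-\eta\tr Y/t=o(1)\|Y\|$, $\|K\|_2\ge c\|Y\|$ and $\|K\|\le\|Y\|/\eta$. The inequality $x-\log(1+x)\ge x^2/(2+2|x|)$ gives the bound $Ce^{-c\|Y\|}$.

In case (C), Fischer's inequality reduces us to the product of the factors
\[
e^{-y/t}\det(1+yH_{A-z_j}),\qquad y=Y_{jj}\ge-1 .
\]
Each factor is at most $e^{C|y|}\prod_{i\le l}(1+y\mu_i)e^{-y\mu_i}$, which is at most $C'e^{-y}$ if $l$ is large and fixed. This proves the first assertion and justifies dominated convergence below.

\emph{Case (S).} Write $S=U(\eta^2+\eta Y)^{1/2}$ with $U$ unitary. With $dU$ the Haar probability,
\[
L(dS)=\frac{\pi^{k(k+1)/2}}{\prod_{j<k}j!}\,\eta^{k^2}\,dY\,dU .
\]
Fix $Y$ and $U$. At $Z=0$ the determinant in \eqref{I} is
\[
\det(S^*S+A^*A)=D_A^k\exp\big(\eta\tr Y/t-\sigma\tr Y^2/2+o(1)\big),
\]
and the inverse of the block matrix is
\[
\cG_S=\begin{pmatrix}S^*(SS^*+AA^*)^{-1}&-A(S^*S+A^*A)^{-1}\\(SS^*+A^*A)^{-1}A^*&S(S^*S+A^*A)^{-1}\end{pmatrix}.
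\]
Restoring $Z$ multiplies the determinant by $\det(1-B)$, where $B=\cG_S\left(\begin{smallmatrix}0&Z\\-Z^*&0\end{smallmatrix}\right)$. Since $\|\cG_S\|_3\to0$, this factor is $\exp(-\tr B-\frac12\tr B^2+o(1))$.

Now replace $S$ by $\eta U$ in $B$. This changes $\tr B$ by $O(\eta|\tr H^2A^*|+\eta^2\|\cG\|_5^5)=o(1)$, and $\tr B^2$ by $O(1/\eta)$. The only term that then depends on $U$ is $\eta^2\tr(H\tH)\tr(U^*ZUZ^*)$. The choice $S=\eta$ gives the denominator of \eqref{I}. The integrand therefore tends to
\[
\exp\big(-\sigma\tr Y^2/2+\sigma\tr U^*ZUZ^*-\sigma\tr ZZ^*\big).
\]
The $Y$ integral equals $(2\pi/\sigma)^{k/2}(\pi/\sigma)^{k(k-1)/2}$. The Harish-Chandra--Itzykson--Zuber formula reads
\[
\int e^{\sigma\tr U^*ZUZ^*}dU=\prod_{j<k}j!\ \frac{\det(e^{\sigma z_i\bar z_j})}{\sigma^{k(k-1)/2}|\Delta(z)|^2}.
\]
Multiplying these constants gives the stated limit.

\emph{Case (C).} The ratio of determinants in \eqref{I} is
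\[
\det(1+B)={\det}_3(1+B)\,e^{\tr B-\frac12\tr B^2},\qquad B=\Big(\bigoplus_j\cG_{A-z_j}\Big)\diag(S-1,S^*-1).
\]
By \eqref{trans}, $\det_3(1+B)$ is continuous in $\cG_A$ for $\|\cdot\|_3$. So is every trace of a product of three or more blocks. Modulo such traces,
\[
\tr B=2\Re\tr(S-1)\tr H,\qquad-\tfrac12\tr B^2=\|S-1\|_2^2\tr H .
\]
The sum of these terms is $(\|S\|_2^2-k)\tr H$. It combines with the weight in \eqref{I} to give $e^{-\vartheta(\|S\|_2^2-k)}$. Hence the integrand converges.
\end{proof}

\subsection{Convergence of the correlation functions}
In both cases, the two lemmas give $I_j=O(\eta^{j^2})$ for admissible matrices. So $\varrho_k$ is locally uniformly bounded.

\emph{Case (S).} Apply Lemma \ref{nu} to the three quadratic forms in $r_{A-z_i}$. By \eqref{r3} and \eqref{trans}, their means are $(\sigma+o(1))\eta^{-2}$, $(\sigma+o(1))\eta^{-2}$ and $o(1/\eta)$. Their fluctuations are $O(\eta^{-3})$, $O(\eta^{-3})$ and $O(\eta^{-2})$. Thus $\eta^2r_{A-z_i}\to\sigma^2$ in every $L^q$, for the normalized measure $\nu_{A-z_j}$.

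Formula \eqref{rho} contains $k(k+1)/2$ factors $r$ and $k$ measures $\nu$. With Lemma \ref{fer} we obtain $\varrho_k\to\det(K_\sigma(z_i,z_j))$. The Ginibre process is determined by its correlation functions, so the point processes converge.

\emph{Case (C).} We show, by downward induction on $j$, that the last assertion of Lemma \ref{fer} holds for $I_j$. Assume it for some $j\ge1$. Let $\cG=\cG_{A-z_j}$, and consider the image of $\nu_{A-z_j}$ under
\[
\varphi\mapsto\Xi=(\cG\Phi,\ \cG^*\Phi,\ \Phi^*\cG\Phi).
\]
As functions of $g$, the linear components of $\Xi$ converge in Hilbert--Schmidt norm, and the quadratic ones converge in trace norm. Lemma \ref{nu} shows that the image measures are tight, and that all moments of $\Xi$ are bounded.

Their Fourier transforms converge by \eqref{four}. Indeed, the integrand there converges, since $\|\varphi\|^2-\tr H$ converges in $L^2$. It is dominated by $|\det(1-iyH-iB)|^{-1}\le C(1+|y|)^{-2}$, where $B$ is a bounded Hermitian matrix. So the image measures converge weakly, to a measure determined by the limits of $\cG$ and $\vartheta$.

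By \eqref{trans}, each $r_{A-z_i}$ is a continuous function of $(\cG,\Xi)$. Suppose that $\Xi$ converges to a point where $\Phi^*\cG\Phi$ is invertible. By \eqref{comp}, the quantities $\cG$ and $\vartheta$ attached to $A_\varphi$ then converge, and so does $I_j(A_\varphi)$. At the other points the integrand in \eqref{rho} tends to $0$, because $r_{A-z_j}\to0$ and $I_j$ is bounded. The extended continuous mapping theorem and uniform integrability complete the induction.

For $A(0)$, the limit of $\cG$ is $\cG_{\bA_\infty}$ and the limit of $\vartheta$ is $\theta$. Hence $\varrho_k$ converges, to a function that depends only on $\theta$ and the $\sigma_\pm^j$.

We must check that these limits determine a law. Let $n(O)$ be the number of eigenvalues in a disc $O$, and let $O'$ be a much larger concentric disc. The Laplacian of $\log D_{A-w}$ is $4\tr H_{A-w}\tH_{A-w}=O(1)$. So $D_{A-w}\asymp|e^{\phi(w)}|^2$ on $O'$, for some holomorphic $\phi$. If $u$ is holomorphic with $l$ zeros in $O$, Jensen's formula gives
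\[
4^l|u(z)|^2\le C\int_{O'}|u|^2,\qquad z\in O .
\]
Apply this in \eqref{KR} to $u(w)=e^{-\phi(w)}\det(A_v+\sqrt t\,G-w)$. With \eqref{bos}, \eqref{comp} and the bound on $I$ for $k=1$, we get
\[
\E\big[n(O)4^{n(O)-1}\big]\le C\int_O\int_{O'}\int r_{A-w}\,d\nu_{A-z}\,L(dw)L(dz)=O(1).
\]
These exponential moments imply convergence in distribution.

\subsection{Return to the original operator}
It remains to compare the zeros of $F(w,0)$ with those of $F(w,w)$. We show that $F(w,\cdot)$ has $o(1)$ zeros in a fixed disc, on average.

For fixed $(w,w')$, \eqref{ell} shows that $\Pi$ is injective on the kernels of $\bA-w\Pi-w'\Pi^\perp$ and of its adjoint. Some $Q$ therefore makes this operator invertible, and so $F(w,w')\ne0$ almost surely. In particular we may ignore the discrete set where $A(w')$ is undefined.

Elsewhere, put $A=A(w')-w$ and $B=A'(w')$. We apply \eqref{KR} in the variable $w'$. The Jacobian is $\|Bv\|^2$ times the squared modulus of the determinant of the compression from $v^\perp$ to $(Bv)^\perp$. The bound $I=O(\eta)$ for $k=1$ applies to this compression, with the same proof. As in \eqref{rho}, the intensity of zeros is thus at most
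\[
C\eta\int\Big(\eta^2(H\varphi|\varphi)(\tH B\varphi|B\varphi)+|(HA^*B\varphi|\varphi)|^2\Big)\,\nu_A(d\varphi).
\]
Let $Y=\tH^{1/2}BH^{1/2}$. By Lemma \ref{nu} and \eqref{der}, this is at most
\[
C\eta^2\big(\|Y\|_2^2+\|\cG\|_3^2\|Y\|_{3/2}^2\big)\le C\big(h\eta^2+(h\eta^2)^{2/3}\big)\longrightarrow0 .
\]
So the measure $\Delta_{w'}\log|F|$ on $\C^2$ tends to $0$ locally in mean. The measure $\Delta_w\log|F|$ is locally bounded in mean, by the bound on $\varrho_1$.

Now consider a deterministic sequence of entire functions $F$ with these two properties. Solve the $\partial\bar\partial$ equation on a large ball. It shows that $\log|F|$ is a pluriharmonic function plus a plurisubharmonic function bounded in $L^1$. After dividing by nonvanishing holomorphic functions, a subsequence of $F$ therefore converges locally uniformly to some $F_\infty\not\equiv0$. Since $\Delta_{w'}\log|F_\infty|=0$, the zero set of $F_\infty$ is a union of lines $w=\mathrm{const}$. By Hurwitz's theorem, the zeros of $F(w,0)$ and of $F(w,w)$ have the same limit.

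By tightness, the difference of the two random zero measures tends to $0$ in probability. This proves Proposition \ref{sup}.\qed

\section{Universality}\label{s6}
In this section $A=A(w)-w$, with $w$ outside the exceptional discrete set. By \eqref{trans}, $A$ satisfies \eqref{r1}. We write $X\prec Y$ if $|X|\le N^\gamma Y$ with probability at least $1-N^{-D}$, for all fixed $\gamma,D>0$ and large $N$. ``With overwhelming probability'' has the corresponding meaning.

\subsection{Delocalization of the Hermite basis}
For $0\le k<N$, put
\[
\beta_k=h^{1/2}\Big(\langle k\rangle^{-1/2}+\min\big(\langle k\rangle^{-1/4},\,N(N-k)^{-2}\big)\Big).
\]
Splitting the sum at $N-k=N^{2/3}$ gives
\begin{equation}\label{beta}
\sum_k\beta_k^{3/2}\le Ch^{3/4}N^{7/24}\le CN^{-1/12}.
\end{equation}

\begin{lem}\label{del}
For all $\omega\ge\sqrt t$ we have $\sqrt t\,\omega\,(H_A(\omega)e_k|e_k)\le C\beta_k$. The same holds for $\tH_A$.
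\end{lem}

\begin{proof}
For $\sqrt t\le\omega\le1$ we have $\sqrt t\,\omega H(\omega)\le H(1)$. So let $\omega\ge1$. Every $v$ in the range of $\Pi$ can be written $v=\Pi u$ with $(\bA-w)u=Av$. It is therefore enough to show that
\[
\omega|(u|e_k)|^2\le C\beta_k\mathcal N^2,\qquad\mathcal N^2=\|(\bA-w)u\|^2+\omega^2\|\Pi u\|^2 .
\]
The classical bound $|e_k(x)|\le C\langle k\rangle^{-1/4}$ for $x^2\le k$ \cite[Lemma 1.5.1]{Th} implies
\[
\int_{|d|\le r}|e_k|^2\le Cr\langle k\rangle^{-1/2}\qquad\text{for all }r>0 .
\]
Take $r=\omega h^{1/2}$. Let $\chi$ be a cutoff equal to $1$ on $\{|d|\le r\}$ and supported in $\{|d|\le Cr\}$. For $r\ge1$, take it of the form $\chi_0(x/r)$. Then
\[
|(u|e_k)|\le\|d\,u\|\,\|d^{-1}(1-\chi)e_k\|+\|\Pi u\|\,\|\chi e_k\|+\|\Pi^\perp u\|\,\|\Pi^\perp\chi e_k\| .
\]
With \eqref{ell}, this gives
\[
\omega|(u|e_k)|^2\le Ch^{1/2}\big(\langle k\rangle^{-1/2}+r\|\Pi^\perp\chi e_k\|^2\big)\mathcal N^2 .
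\]
This suffices for $r\le1$. For $r\ge1$, we have
\[
\|\Pi^\perp\chi e_k\|\le\frac{\|[\partial_x^2,\chi]e_k\|}{N-k}\le\frac{C\sqrt N}{r(N-k)} .
\]
This gives one term of the minimum in $\beta_k$. For the other, take the geometric mean of two bounds: $|(u|e_k)|^2\le Ch\langle k\rangle^{-1/2}\mathcal N^2$, from the case $r=1$, and the trivial $|(u|e_k)|^2\le\mathcal N^2/\omega^2$.
\end{proof}

\subsection{Estimates for Gaussian entries}
Put
\[
\eta_*=\max\big(\sqrt t,\ h^{-1/2}e^{-1/(2\sigma t)}\big),\qquad\eps_*=t/\eta_*\ge N^{-C}.
\]
We index the $2N$ entries of $\cG$ by two copies of the Hermite basis, each with the weights $\beta_k$.

\begin{lem}\label{gau}
Let $X=A+\sqrt t\,G$. Uniformly in $w$:
\begin{enumerate}
\item $\sqrt t\,\cG_X(\eps)_{aa}\prec\beta_a$ for all $a$ and all $\eps\ge\eps_*$.
\item For fixed $c>0$ and $\eps=N^{-c}\eps_*$, we have $\E\log\det(1+\eps^2(X^*X)^{-1})\to0$.
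\end{enumerate}
\end{lem}

\begin{proof}
Set
\[
n(\eps)=\eps^2\tr H_X(\eps),\qquad\omega=\eps+tn(\eps)/\eps,\qquad\ell=\omega\eps/t=n(\eps)+\eps^2/t .
\]
By unitary invariance, we may work in bases where $A=\diag(a_k)$ with $a_k\ge0$. Apply Schur's formula to the $k$th row and column of $X$, together with the Hanson--Wright inequality and interlacing. The inverse of the $k$th $2\times2$ diagonal block of $\cG_X(\eps)$ is then
\[
\begin{pmatrix}\omega&a_k\\-a_k&\omega\end{pmatrix}+O_\prec\big(\sqrt t+t\sqrt{n(\eps)+1}/\eps\big).
\]
For $\ell\ge1$ the error is $O_\prec(\omega\ell^{-1/2})$. Fix a small $\gamma>0$. With overwhelming probability, simultaneously for all $\eps\in[N^{-C},N^C]$ with $\ell\ge N^{\gamma/2}$, we obtain
\begin{equation}\label{sc}
\eps H_X(\eps)_{kk}=(1+o(1))\frac\omega{a_k^2+\omega^2},\qquad1-\frac\eps\omega=(1+o(1))\,t\tr H_A(\omega).
\end{equation}
The second relation is the sum of the first over $k$. Put $\eps'=N^\gamma\eps_*$.

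(1) We claim that $\ell(\eps')\ge N^{\gamma/2}$. Otherwise, since $\ell$ is increasing, $\ell=N^{\gamma/2}$ at some $\eps>\eps'$. At this point,
\[
N^{\gamma/4}\sqrt t\le\omega\le N^{-\gamma/2}\eta_* .
\]
In particular $\eta_*>\sqrt t$. So $1/t=\sigma\log(1/h\eta_*^2)=O(\log N)$ and $\eta_*\ge N^{\gamma/2}$. Then \eqref{r1} gives $\tr H_A(\omega)\ge1/t+\sigma\gamma\log N-C$, which contradicts \eqref{sc}.

Thus \eqref{sc} holds for $\eps\ge\eps'$, and there $\omega\ge\sqrt t$. The law of $X$ is invariant under conjugation by diagonal unitary matrices. This conjugation preserves $\omega$ and the diagonal of $H_X$. Khintchine's inequality therefore gives
\[
\eps(H_X(\eps)e|e)\prec\omega(H_A(\omega)e|e)
\]
for every deterministic vector $e$. Now apply Lemma \ref{del}, and argue in the same way for $\tH_X$. Since $\eps^2H_X(\eps)$ is increasing, passing from $\eps'$ down to $\eps_*$ costs at most $N^\gamma$. As $\gamma$ is arbitrary, (1) follows.

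(2) We first show that $n(\eps')\le N^{3\gamma}$ with overwhelming probability. Otherwise $\omega\ge N^{2\gamma}\eta_*$ and $\eps'/\omega\to0$. So \eqref{sc} gives $t\tr H_A(N^\gamma\eta_*)\ge1-o(1)$.

If $N^\gamma\eta_*<1$, the left side is $O(N^{-2\gamma}\log N)$. If $N^\gamma\eta_*\ge1$, then \eqref{r1} gives
\[
\tr H_A(N^\gamma\eta_*)\le\min\big(1/t-2\sigma\gamma\log N,\ \sigma\log(1/h)\big)_++C\le(1-c_\gamma)/t .
\]
Both cases give a contradiction. The same argument works when the noise has variance in $[t/2,t]$.

Write $X=Y+\sqrt s\,G$ with $s=N^{-5\gamma}\eps'^2\le t/2$, where $Y$ is independent of the new matrix $G$. Let $P$ project onto the right singular vectors of $Y$ with singular values at most $\eps'$. Let $E$ be the partial inverse of $Y$, so that $EY=1-P$. With overwhelming probability,
\[
\operatorname{rank}P\le2N^{3\gamma},\qquad s\|E\|_2^2\le2N^{-2\gamma}.
\]
We have the identity $X^{-1}=(1+\sqrt s\,EG)^{-1}(E+PX^{-1})$. Wick's formula gives
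\[
\E\|(EG)^lB\|_2^2\le l!\,\|E\|_2^{2l}\|B\|_2^2 .
\]
By hypercontractivity, $\|(\sqrt s\,EG)^l\|\le1/2$ for a large fixed $l$, and the Neumann series yields
\[
\|X^{-1}\|\le C\big(\|E\|_2+\|P\|_2\|PX^{-1}\|\big),
\]
both with overwhelming probability.

For a unit vector $v$, $\|v^*X^{-1}\|^{-1}$ is the distance from $Xv$ to $X(v^\perp)$. Hence $\E\|v^*X^{-1}\|\le\sqrt{\pi/s}$, as in \cite{SST}. On the good event, $\|X^{-1}\|$ therefore has expectation at most $CN^{7\gamma}/\eps'$. Splitting the singular values of $X$ at $\eps'$ gives
\[
\log\det\big(1+\eps^2(X^*X)^{-1}\big)\le Cn(\eps')\big(\eps\|X^{-1}\|+(\eps/\eps')^2\big).
\]
The expectation on the good event is $O(N^{10\gamma-c})$. The complement contributes $o(1)$, by Cauchy--Schwarz and $\E\|X^{-1}\|\le N\sqrt{\pi/t}$. Choose $\gamma<c/10$.
\end{proof}

\subsection{Comparison with Gaussian entries}
Let $b_{jk}=(\beta_j\beta_k)^{1/2}$, so that $\sum b_{jk}^3\le CN^{-1/6}$ by \eqref{beta}. Replace $q_{jk}$ by $0$ when $|q_{jk}|>N^{-1/50}/b_{jk}$. By \eqref{moments}, this changes $Q$ with probability $O(N^{3/50-1/6})$. It changes the first moments by $O(N^{2/50}b_{jk}^2)$ and the second moments by $O(N^{1/50}b_{jk})$. Truncate Gaussian entries in the same way; with overwhelming probability they are unchanged.

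A \emph{hybrid} is a matrix $X=A+Q$ in which each entry has one of the two truncated laws. Let $u$ be a smooth function of $Q$. By Taylor's formula, exchanging the law of one entry changes $\E u$ by at most
\begin{equation}\label{lind}
CN^{2/50}\,b_{jk}^3\ \max_{1\le l\le3}\E\sup\big|b_{jk}^{-l}\partial_{jk}^lu\big| .
\end{equation}
Here the supremum runs over the allowed values of that entry.

Put $\Gamma_{ab}(\eps)=\sqrt t\,(\beta_a\beta_b)^{-1/2}\cG_X(\eps)_{ab}$ and $K=N^{1/200}$. We claim that
\begin{equation}\label{boot}
\Gamma_{aa}(\eps)\prec1\qquad\text{for all hybrids, all $a$, and all }\eps\ge\eps_* .
\end{equation}
This is trivial for $\eps\ge N^C$. Suppose that it holds for $\eps\ge\eps_0$. The function $\eps\,\cG_{aa}(\eps)$ is increasing, and $|\partial_\eps\cG_{ab}|\le(\cG_{aa}\cG_{bb})^{1/2}/\eps$. Integrating from infinity, we get
\begin{equation}\label{crude}
\max_{a,b}|\Gamma_{ab}(\eps)|\prec K\qquad\text{for }\eps\ge\eps_0/K .
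\end{equation}
Since $K^2N^{-1/50}=N^{-1/100}$, a resolvent expansion shows that varying one entry within its allowed range changes each $\Gamma_{ab}$ by $o(1)$. It also gives $|\partial_{jk}^l\Gamma_{ab}|\prec K^{l+1}b_{jk}^l$.

Now let $\eps\ge\max(\eps_0/K,\eps_*)$, and let $M_p$ be the maximum of $\E\Gamma_{aa}(\eps)^p$ over all hybrids. Exchange the entries one at a time and apply \eqref{lind}. With Lemma \ref{gau}(1), we find
\[
M_p\le N^{o(1)}+N^{2/50-1/6+o(1)}K^6(1+M_p).
\]
The factor in front of $1+M_p$ tends to $0$, so $M_p\le N^{o(1)}$ for every $p$. A bounded number of such steps proves \eqref{boot}. In particular, \eqref{crude} holds with $\eps_0=\eps_*$.

\subsection{End of the proof of Theorem \ref{main}}
Take $\eps=\eps_*/K$, and define
\[
L_\eps(w)=\log|f(w)|+\tfrac12\log\det(X^*X+\eps^2),\qquad X=A(w)-w+Q .
\]
By \eqref{F}, $\cZ_h=\Delta L_0/2\pi$. The product of $f$ with any minor of $X$ is, up to sign, a derivative of $F(w,w)$ with respect to entries of $Q$. It is therefore entire. By the Cauchy--Binet formula, $e^{2L_\eps}$ is a sum of squared moduli of entire functions, so $L_\eps$ is subharmonic.

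By \eqref{crude}, $|\partial^l_{jk}L_\eps(w)|\prec K^lb_{jk}^l$, and likewise for $L_{2\eps}$. Apply \eqref{lind} to smooth bounded functions of the variables
\[
\int L_\eps\,\Delta\phi\quad(\phi\in C_c^\infty),\qquad L_{2\eps}(w)-L_\eps(w).
\]
For the first variable, the derivatives are estimated by Minkowski's inequality in $w$. The total error is $N^{2/50-1/6+o(1)}K^3=o(1)$. So these variables have the same limit laws as in the Gaussian case.

Propositions \ref{sub} and \ref{sup} and Lemma \ref{gau}(2) now show, for general $\alpha$, that
\[
\Delta L_\eps/2\pi\to\cZ^\theta\ \text{ in distribution},\qquad L_{2\eps}(w)-L_\eps(w)\to0\ \text{ in probability}.
\]
We have $L_{2\eps}-L_\eps\ge c\,n(\eps)$. We also have $0\le L_\eps-L_0\le n(\eps)$ whenever $n(\eps)\le1/2$. Thus $L_\eps-L_0\to0$ locally in measure, in probability.

On a large disc, subtract from $L_\eps$ and $L_0$ the harmonic part of the Riesz decomposition of $L_\eps$. Since the mass of $\Delta L_\eps$ is tight, both functions become bounded above, and the first becomes bounded in $L^1$. By the compactness theorem for subharmonic functions \cite[Theorem 4.1.9]{Ho}, convergence in measure implies $L_\eps-L_0\to0$ in $L^1_{\rm loc}$. Hence $\cZ_h\to\cZ^\theta$.

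We now remove the finite rank operator added in Section \ref{s32}, which we take of norm at most $e^{-1/h}$. At a fixed nonexceptional $w$, the bound $n(\eps)\le1/2$ gives $\|X^{-1}\|\le1/\eps$. With \eqref{ell} and its adjoint version, this gives $\|(\bA-w+Q)^{-1}\|\le N^C$ with probability tending to $1$. The original operator is then also invertible at $w$, so its spectrum is discrete. For fixed $h$, its eigenvalues are the limits of the perturbed ones as the added operator tends to $0$. Taking that operator small enough yields the convergence for $P^\delta$ itself.

Finally, let $\theta_n\to\theta$. Choose $h_n\to0$ and $\delta_n$ in the allowed range such that $h_n/\delta_n^2-T_{h_n}\to\theta$, and such that the distance between the laws of $\cZ_{h_n}$ and $\cZ^{\theta_n}$ tends to $0$. Then $\cZ^{\theta_n}\to\cZ^\theta$, which proves continuity.\qed

\section{Correlation functions of the determinant of GAFs}\label{s7}
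\begin{proof}[Proof of Theorem \ref{rep}]
Let $\mathbf g_0=(g^{ij})$. Its law has full support in the space $\mathcal E$ of entire $J\times J$ matrix functions. Given points $w_1,\dots,w_k$ and unit vectors $v_1,\dots,v_k$, define
\[
y_l=\mathbf g_{l-1}(w_l)v_l,\qquad
\mathbf g_l(w)=\mathbf g_{l-1}(w)(1-v_lv_l^*)+\frac{\mathbf g_{l-1}(w)v_l-y_l}{w-w_l}\,v_l^* .
\]
The map $\mathbf g_0\mapsto(y,\mathbf g_k)$ is a linear homeomorphism from $\mathcal E$ onto $\C^{Jk}\times\mathcal E$. This remains true when some of the $w_l$ coincide. So $y$ is a nondegenerate Gaussian vector, and the law of $\mathbf g_k$ given $y=0$ has full support.

When $y_l=0$, we have $\det\mathbf g_{l-1}=(w-w_l)\det\mathbf g_l$. Applying \eqref{KR} $k$ times, we find that the $k$-point function is
\[
\Big(\frac{\pi^{J-1}}{(J-1)!}\Big)^k|\Delta(w)|^2\int p_y(0)\,\E\Big[\prod_{l=1}^k|\det\mathbf g_k(w_l)|^2\ \Big|\ y=0\Big]\,dv_1\cdots dv_k ,
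\]
where $p_y$ is the density of $y$. All covariances are continuous in $(w,v)$, so the integrand is continuous and positive. This proves the first assertion.

For the second, normalize each $g^{ij}(w)$ to have variance $1$. The logarithm of the modulus of the resulting determinant is
\[
\xi(w)=\log|\det\mathbf g_0(w)|-\sigma|w|^2/2 .
\]
Its law does not depend on $w$, and it has finite variance. The normalized entries at $w$ and $w'$ have correlations of modulus at most $e^{-c|w-w'|^2}$. Gebelein's inequality gives $|\operatorname{Cov}(\xi(w),\xi(w'))|\le Ce^{-c|w-w'|^2}$. For real $\phi\in C_c^\infty(\C)$, it follows that
\[
\operatorname{Var}\langle\cZ^{+\infty},\phi(\cdot/R)\rangle=\operatorname{Var}\Big(\frac1{2\pi R^2}\int(\Delta\phi)(w/R)\,\xi(w)\,L(dw)\Big)=O(R^{-2}).
\]
For the Ginibre process, the same variance is
\[
\frac12\iint|\phi(w/R)-\phi(w'/R)|^2\,|K_\sigma(w,w')|^2\,L(dw)L(dw')\longrightarrow\frac1{4\pi}\|\nabla\phi\|_{L^2}^2 .
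\]
Both processes have intensity $\sigma/\pi$, so their two-point functions differ.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ASS} I.~Afanasiev, M.~Shcherbina and T.~Shcherbina, \emph{Universality of the second correlation function of the deformed Ginibre ensemble}, arXiv:2405.00617.
\bibitem{AW} J.-M.~Aza\"\i s and M.~Wschebor, \emph{Level sets and extrema of random processes and fields}, Wiley, 2009.
\bibitem{CEH} G.~Cipolloni, L.~Erd\H os and J.~Henheik, \emph{On a Rosenzweig--Porter-type model}, arXiv:2607.02446.
\bibitem{Fy} Y.~V.~Fyodorov, \emph{Kac--Rice inspired approach to non-Hermitian random matrices}, arXiv:2506.21058.
\bibitem{Gi} J.~Ginibre, \emph{Statistical ensembles of complex, quaternion, and real matrices}, J. Math. Phys. \textbf{6} (1965).
\bibitem{Gr} J.~Grela, \emph{Diffusion method in random matrix theory}, J. Phys. A \textbf{49} (2016).
\bibitem{Ha} M.~Hager, \emph{Instabilit\'e spectrale semiclassique d'op\'erateurs non-autoadjoints II}, Ann. Henri Poincar\'e \textbf{7} (2006).
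\bibitem{HS} M.~Hager and J.~Sj\"ostrand, \emph{Eigenvalue asymptotics for randomly perturbed non-selfadjoint operators}, Math. Ann. \textbf{342} (2008).
\bibitem{Ho} L.~H\"ormander, \emph{The analysis of linear partial differential operators I, III}, Springer, 1983, 1985.
\bibitem{Ho2} L.~H\"ormander, \emph{On the asymptotic distribution of the eigenvalues of pseudodifferential operators in $\R^n$}, Ark. Mat. \textbf{17} (1979).
\bibitem{KY} A.~Knowles and J.~Yin, \emph{Anisotropic local laws for random matrices}, Probab. Theory Related Fields \textbf{169} (2017).
\bibitem{MO} A.~Maltsev and M.~Osman, \emph{Bulk universality for complex non-Hermitian matrices with independent and identically distributed entries}, Probab. Theory Related Fields (2024); arXiv:2310.11429.
\bibitem{NS} F.~Nazarov and M.~Sodin, \emph{Correlation functions for random complex zeroes: strong clustering and local universality}, Comm. Math. Phys. \textbf{310} (2012).
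\bibitem{NV} S.~Nonnenmacher and M.~Vogel, \emph{Local eigenvalue statistics of one-dimensional random nonselfadjoint pseudodifferential operators}, J. Eur. Math. Soc. \textbf{23} (2021), 1521--1612. Section numbers and normalizations refer to the 2017 preprint arXiv:1711.05850.
\bibitem{Os} M.~Osman, \emph{Bulk universality for sparse complex non-Hermitian random matrices}, arXiv:2508.03631.
\bibitem{SST} A.~Sankar, D.~Spielman and S.-H.~Teng, \emph{Smoothed analysis of the condition numbers and growth factors of matrices}, SIAM J. Matrix Anal. Appl. \textbf{28} (2006).
\bibitem{TV} T.~Tao and V.~Vu, \emph{Random matrices: universality of local spectral statistics of non-Hermitian matrices}, Ann. Probab. \textbf{43} (2015).
\bibitem{Th} S.~Thangavelu, \emph{Lectures on Hermite and Laguerre expansions}, Princeton University Press, 1993.
\bibitem{Vo} M.~Vogel, \emph{Two point eigenvalue correlation for a class of non-selfadjoint operators under random perturbations}, Comm. Math. Phys. \textbf{350} (2017).
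\bibitem{Zh} L.~Zhang, \emph{Bulk universality for deformed GinUEs}, arXiv:2403.16120.
\end{thebibliography}
\end{document}
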